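\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Y{\mathbb Y}
\def\T{\mathbb T}
\def\B{\mathbb B}
\def\HH{{\cal H}}
\def\cW{{\cal W}}
\def\cT{{\cal T}}
\def\ch{\check H}
\def\e{\epsilon}
\def\dl{\delta}
\def\pa{\partial}
\def\bs{\setminus}
\def\la{\langle}
\def\ra{\rangle}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\begin{document}

\begin{center}{\Large\textbf{On the product problem for Almgren minimal sets: a counterexample with cones, and products with a line}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\large\textbf{Abstract.}}

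We construct two explicit Almgren minimal cones whose product is not Almgren minimal. This answers a question of G.~David in the negative. The measure of the product can even be made arbitrarily small by a deformation. We also determine the dimensions in which multiplication by a line preserves minimality. If $E$ is Almgren minimal of dimension $d\ne2$ in $\R^n$, or in a convex domain, then so are $E\times\R^k$ and the product of $E$ with any area minimizing boundary. For $d=2$ this fails for a set in the unit ball of $\R^3$. The common tool is a cohomological characterization of Almgren minimality for $d\ne2$.

\medskip
\centerline{\large\textbf{R\'esum\'e.}}

Nous construisons deux c\^ones minimaux d'Almgren dont le produit n'est pas minimal, ce qui r\'epond \`a une question de G.~David. En revanche, si $E$ est minimal de dimension $d\ne2$ dans un ouvert convexe, son produit avec $\R^k$, ou avec un bord d'aire minimale, reste minimal. Ceci est faux pour $d=2$. Les preuves reposent sur une caract\'erisation cohomologique de la minimalit\'e.

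\setcounter{section}{-1}
\section{Introduction}

This paper shows that the class of Almgren minimal cones is not closed under products. It also shows that $2$ is the only dimension in which a minimal set in a convex domain can lose its minimality when it is multiplied by a line.

A closed set is minimal in the sense of Almgren \cite{Al} when no compactly supported Lipschitz deformation lowers its Hausdorff measure. The deformations need not be injective, and overlaps are counted once. This is the usual model for soap films. Blow-up limits of minimal sets are minimal cones \cite{DJT}, so these cones describe the possible singularities. In $\R^3$ the two-dimensional ones are the planes and the cones $\Y$ and $\T$ \cite{Ta}. In higher dimensions examples are hard to find, and one would like operations that produce new minimal cones from old ones.

David \cite[Remark 8.22]{DJT} asked whether the orthogonal product is such an operation. As Liang points out in \cite{L4}, the question was open even when one factor is $\R$. The obstacle there is that a slice of a deformation of $E\times\R$ need not be a deformation of $E$. The earlier results are affirmative, and assume extra structure:

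(1) $E\times\R^k$ is minimal when $E$ is topologically minimal, a stronger property defined through the homology of the complement \cite{L1}.

(2) The product of two one-dimensional $\Y$ sets is minimal \cite{L2}. Huang, Liang and Zhang \cite{HLZ} recently extended this to any two cones over codimension two skeleta of regular simplices, for instance $\T\times\T$.

(3) The product of a paired calibrated set with a suitable calibrated hypersurface is minimal. The hypersurface is smooth in \cite{L3}, and may have a small singular set in \cite{L4}.

Our first theorem says that the general answer is no. Let $\mathfrak t$ be the space of real $3\times3$ matrices $t=(t_{lj})$ each of whose rows has sum zero. We read the column index modulo $3$, and set
\be\label{xizeta}
\xi(t)=\frac1{\sqrt{27}}\Big(e^{i(t_{1j}+t_{2j'}+t_{3j''})}\Big)_{j,j',j''}\in\C^{27},\qquad
\zeta(t)=\frac13\Big(e^{i(t_{lj}-t_{l,j+1})}\Big)_{l,j}\in\C^9 .
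\ee
For an integer $a\ge1$, define the cones
\be\label{cones}
\begin{split}
C_2^a&=\{e^{i\theta}x:\ \theta\in\R,\ x\in\R^{a+1}\}\subset\C^{a+1},\\
C_3^a&=\{(u\,\xi(t),\ x\otimes\zeta(t)):\ u\ge0,\ x\in\R^a,\ t\in\mathfrak t\}\subset\C^{27}\times\C^{9a}.
\end{split}
\ee
Their dimensions are $a+2$ and $a+7$.

\begin{thm}\label{A} There is an integer $a_0$ such that the following holds for all $a,b\ge a_0$ with $a$ even.

$1^\circ$ $C_2^a$ and $C_3^b$ are Almgren minimal cones.

$2^\circ$ $C_2^a\times C_3^b$ is not Almgren minimal. More precisely, let $Q$ be the product of the two closed unit balls. For each $\e>0$ there is a deformation $\varphi$ in $Q$ with $\HH^{a+b+9}(\varphi((C_2^a\times C_3^b)\cap Q))<\e$.

$3^\circ$ If $a=b+5$, the orthogonal union $C=C_2^a\cup C_3^b$ is an Almgren minimal cone, and $C\times C$ is not Almgren minimal.
\end{thm}

By $2^\circ$, a product of minimal cones need not even be quasiminimal in the sense of \cite{DS}. The second theorem concerns products with a line.

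\begin{thm}\label{B} $1^\circ$ Let $U\subset\R^n$ be open and convex, and let $E$ be Almgren minimal of dimension $d\ne2$ in $U$. Then $E\times\R^k$ is Almgren minimal in $U\times\R^k$ for every $k$. Moreover, if $M$ is an area minimizing boundary in a convex open set $V\subset\R^m$, then $E\times M$ is Almgren minimal in $U\times V$.

$2^\circ$ There is a two-dimensional Almgren minimal set $E$ in the open unit ball $\B\subset\R^3$ such that $E\times\R$ is not Almgren minimal in $\B\times\R$.
\end{thm}

In contrast with (3), part $1^\circ$ assumes no calibration on either factor, and $E$ has arbitrary codimension.

Both theorems depend on the following result. Roughly, $E$ is called cohomologically minimal if it has least measure among the sets that span all that $E$ spans, for every coefficient group; see Definition \ref{coh}.

\begin{thm}\label{C} For $d\ne2$, a $d$-dimensional set in a convex open set is Almgren minimal if and only if it is cohomologically minimal. For $d=2$, an Almgren minimal set $E$ in a convex open set is cohomologically minimal if and only if $E\times\R$ is Almgren minimal.
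\end{thm}

Here is the idea of the counterexample. The cone $C_2^a$ is nonorientable, and is held in place only by a class of order $2$. The cone $C_3^b$ has a triple junction whose three sheets are permuted cyclically as one travels along the junction. It is held in place only by a class of order $3$. Since $\Z_2\otimes\Z_3=0$, nothing holds the product.

Several ingredients come from earlier work. The interplay between the primes $2$ and $3$ goes back to Adams' example, in the appendix to \cite{Re}, of a surface that retracts onto its boundary. White \cite{Wh} showed, for area counted with multiplicity, that homotopy problems reduce to homology problems in dimensions at least $3$. Theorem \ref{C} is a counterpart for sets. Cohomological spanning conditions are used in \cite{HP}, and obstruction theory is used to build retractions in \cite{DK} and \cite{CL}. The cone $C_2^a$ consists of real matrices of rank at most one, and its minimality mod $2$ is known \cite{KL}. Our treatment of $C_3^b$ combines Lawlor's vanishing retractions \cite{La} with the separation property of $\Y$ \cite{LM}. That high dimension favours Lawlor's method is exploited, for smooth links, in \cite{Zh}.

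The article is organized as follows.

Section 1 contains the definitions, an approximation lemma and an extension lemma. In Section 2 we turn cohomological competitors into deformations.

In Section 3 we prove that the cones (\ref{cones}) are minimal, and in Section 4 that their product is not.

Section 5 proves Theorem \ref{B} and the two-dimensional part of Theorem \ref{C}. Section 6 lists the resulting new singularities and the cases that remain open.

\section{Definitions and preliminaries}

\subsection{Basic notation}

$B(F,r)$ and $\bar B(F,r)$ are the open and closed $r$-neighborhoods of a set $F$. The open unit ball of any Euclidean space is denoted by $\B$.

A \emph{body} is a compact convex set $Q$ with nonempty interior $Q^\circ$. The nearest point projection onto $Q$, which is $1$-Lipschitz, is denoted by $\pi_Q$. For a set $E$ we write
$$E_Q=E\cap Q,\qquad \dot E_Q=E\cap\pa Q .$$

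``Rectifiable'' means countably rectifiable up to a null set.

$H^*$ is singular cohomology, and $\ch^*$ is \v Cech cohomology of compact pairs. We use the standard properties of $\ch^*$ \cite[Chapter 6]{Sp}. It is exact and homotopy invariant, it has Mayer--Vietoris sequences for closed covers, and $\ch^*(X,A)$ depends only on $X\bs A$. For a pair contained in a body $Q$, it is the direct limit of $H^*$ over pairs of relatively open neighborhoods in $Q$. Also, $\ch^j(X;G)$ is the set of homotopy classes of maps $X\to K(G,j)$ \cite{Hu}. All coefficient groups are finitely generated and abelian.

\subsection{Two notions of minimality}

Throughout, $1\le d<n$, $U\subset\R^n$ is open and convex, and $E\subset U$ is relatively closed with locally finite $\HH^d$ measure.

\begin{defn} A deformation in a body $Q$ is a Lipschitz map $\varphi:\R^n\to\R^n$ with $\varphi(Q)\subset Q$ and $\varphi=id$ outside $Q^\circ$. The set $E$ is Almgren minimal in $U$ if
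$$\HH^d(E_Q)\le\HH^d(\varphi(E_Q))$$
for every body $Q\subset U$ and every deformation $\varphi$ in $Q$.
\end{defn}

Because $U$ is convex, this agrees with the definition in \cite{L4}: every compact subset of $U$ lies inside a body, and $\varphi$ is joined to the identity by the linear homotopy. Almgren minimal sets are rectifiable \cite{Al,DS}.

\begin{rem}\label{amb} If $E\times\{0\}$ is Almgren minimal in $U\times\R^l$, then $E$ is Almgren minimal in $U$. Indeed a deformation $\varphi$ in $Q$ extends to the deformation $(x,y)\mapsto(x+(1-|y|)_+(\varphi(x)-x),y)$ in $Q\times\bar\B$.
\end{rem}

\begin{defn}\label{coh} Let $Q\subset U$ be a body. A compact set $F$ with $\dot E_Q\subset F\subset Q$ is a cohomological competitor for $E$ in $Q$ if, for every $G$ and every $u\in\ch^{d-1}(F;G)$, the restriction of $u$ to $\dot E_Q$ extends to a class in $\ch^{d-1}(E_Q;G)$.

The set $E$ is cohomologically minimal in $U$ if it is $d$-rectifiable, and $\HH^d(E_Q)\le\HH^d(F)$ for every body $Q\subset U$ and every $d$-rectifiable cohomological competitor $F$ in $Q$.
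\end{defn}

The coboundary $\ch^{d-1}(F;G)\to\ch^d(Q,F;G)$ is onto, and a class on $\dot E_Q$ extends to $E_Q$ exactly when its coboundary vanishes. So $F$ is a cohomological competitor if and only if
\be\label{rel}
\mbox{the restriction map }\ch^d(Q,F;G)\to\ch^d(E_Q,\dot E_Q;G)\mbox{ is zero for every }G.
\ee

\subsection{Approximation and extension}

The first lemma squeezes a whole neighborhood of a rectifiable set at almost no cost. Statements of this type are familiar (compare \cite{Al,Lab}), and we prove the one we need.

\begin{lem}\label{squeeze} Let $F\subset S\subset\R^n$ be compact, with $\HH^d(S)<\infty$ and $F$ $d$-rectifiable. For each $\e>0$ there are $\dl>0$ and a Lipschitz map $g:\R^n\to\R^n$ such that $|g-id|\le\e$, $g=id$ outside $B(F,\e)$, and
$$\HH^d\big(g(S\cup\bar B(F,\dl))\big)\le\HH^d(S)+\e .$$
\end{lem}

\begin{proof} Fix $\eta>0$. Choose disjoint compact sets $F_1,\dots,F_l\subset F$, each contained in the graph of a $1$-Lipschitz map over a $d$-plane, whose union $F'$ satisfies $\HH^d(F\bs F')<\eta$. Let $\pi_i$ be the vertical projection onto the $i$-th graph. The map $\pi_i-id$ is $\sqrt2$-Lipschitz and vanishes on $F_i$. With $\chi(s)=\min\{1,(2-s)_+\}$, set
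$$g_1(x)=x+\sum_i\chi\big(d(x,F_i)/r\big)\,(\pi_i(x)-x).$$
For small $r$ the terms of the sum have disjoint supports. Then $g_1$ is $6$-Lipschitz, maps $B(F',r)$ into the union of the graphs, and moves only points of $B(F',2r)\bs F'$. The measure of $S\cap B(F',2r)\bs F'$ tends to $0$ with $r$. So we may assume that $S_1=g_1(S)$ has measure at most $\HH^d(S)+\eta$.

The compact set $R=g_1(F\bs B(F',r))$ has measure at most $6^d\eta$. Take a grid of closed cubes. Let $W$ be the union of the cubes that meet $R$ and of their neighbors. If the grid is fine enough, $\HH^d(S_1\cap W)\le(6^d+1)\eta$.

Let $g_2$ be a Federer--Fleming projection of $S_1$ in $W$ (see \cite[Chapter 3]{DS}). It is Lipschitz, equals the identity outside $W$, preserves each cube, sends $S_1\cap W$ into the union of $\pa W$ and the $d$-skeleton, and satisfies $\HH^d(g_2(S_1\cap W))\le C(n)\HH^d(S_1\cap W)$. It is a composition of maps which are radial projections in the faces, except in small balls that avoid the successive compact images of $S_1$. The cubes that meet $R$ do not meet $\pa W$. Hence $g_2$ sends a bounded open neighborhood $O$ of $R$ into the $d$-skeleton.

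Put $g=g_2\circ g_1$. If $\eta$, $r$ and the grid are small enough, then $g$ has the first two properties and $\HH^d(g(S))\le\HH^d(S)+\e/2$. The set $B(F',r)\cup g_1^{-1}(O)$ is a neighborhood of $F$ whose image under $g$ has finite $\HH^d$ measure. Thus the compact sets $g(S\cup\bar B(F,\dl))$ have finite measure for small $\dl$. They decrease to $g(S)$ as $\dl\to0$, and the lemma follows.
\end{proof}

The second lemma is the classical Hopf--Eilenberg extension theorem.

\begin{lem}\label{hopf} Let $P$ be a nonempty finite polyhedron. Suppose that $d=1$, or that $d\ge3$ and $P$ is $(d-2)$-connected. Then there are a group $G$ and a class $\iota\in\ch^{d-1}(P;G)$ with the following property. If $A\subset X\subset\R^n$ are compact, $\HH^{d+1}(X)=0$, and $f:A\to P$ is a continuous map such that $f^*\iota$ extends to $X$, then $f$ extends to a continuous map $X\to P$.
\end{lem}

\begin{proof} Attach cells of dimension at least $d+1$ to $P$ so as to kill all homotopy groups in degrees $\ge d$, and call the result $P'$. If $d\ge3$, then $P'$ is a $K(G,d-1)$ with $G=\pi_{d-1}(P)=H_{d-1}(P)$, and we let $\iota$ be the class of the inclusion $P\to P'$. If $d=1$, the components of $P'$ are contractible, and we let $\iota$ be a locally constant integer valued function that distinguishes the components of $P$.

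In both cases the hypothesis implies that $f:A\to P'$ is homotopic to the restriction of a map $X\to P'$. By compactness all this takes place in a finite subcomplex, and Borsuk's homotopy extension theorem extends $f$ to a map from $X$ to that subcomplex. The topological dimension of $X$ is at most $d$ \cite[Chapter VII]{HW}. So a map from $X$ has no stable value in an open cell of dimension greater than $d$ \cite[Chapter VI]{HW}. We can therefore push the extension off the added cells, in order of decreasing dimension, without changing it on $A$.
\end{proof}

\section{Almgren minimality and cohomological minimality}

\begin{thm}\label{realize} Let $d\ne2$, and let $Q,Q'\subset U$ be bodies with $Q\subset (Q')^\circ$. Let $F$ be a $d$-rectifiable cohomological competitor for $E$ in $Q$, with finite measure. Then for each $\e>0$ there is a deformation $\varphi$ in $Q'$ such that
\be\label{real}\HH^d(\varphi(E_{Q'}))\le\HH^d(F)+\HH^d(E_{Q'}\bs Q)+\e.\ee
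\end{thm}

\begin{proof} We may assume $2\e<d(Q,\pa Q')$. Apply Lemma \ref{squeeze} to $F$ and $S=F\cup(E_{Q'}\bs Q^\circ)$, and get $g$ and $\dl$. The map $g$ is a deformation in $Q'$. Since $\dot E_Q\subset F$, we have $\HH^d(S)=\HH^d(F)+\HH^d(E_{Q'}\bs Q)$. It suffices to find a deformation $f$ in $Q$ such that
\be\label{goal} f(E_Q)\subset\bar B(F,\dl)\cup Z'\quad\mbox{with }\HH^d(Z')=0,\ee
because $\varphi=g\circ f$ then satisfies (\ref{real}).

Divide a large cube containing $Q'$ into closed cubes of diameter less than $\dl$. Let $Z$ be the $(d-1)$-skeleton, and let $P$ be the union of $Z$ and the small cubes that meet $F$. Then $P$ is a neighborhood of $F$. It has the same $(d-1)$-skeleton as the large cube, so it is $(d-2)$-connected when $d\ge3$.

Let $\iota$ be the class given by Lemma \ref{hopf}. Its restriction to $\dot E_Q$ comes from a class on $F$, and hence extends to $E_Q$. So there is a continuous map $f_0:E_Q\to P$ with $f_0=id$ on $\dot E_Q$.

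It remains to make this map Lipschitz. Let $r$ be a Lipschitz retraction of a neighborhood of $P$ onto $P$. By compactness, the points of $E_Q$ that are close to $\pa Q$ are close to $\dot E_Q$. Such points lie in $P$ and are moved little by $f_0$. By approximation and a cutoff we therefore find a Lipschitz map $f_1:E_Q\to\R^n$, as close to $f_0$ as we wish, which is the identity near $\pa Q$.

Put $f=\pi_Q\circ r\circ f_1$ on $E_Q$ and $f=id$ on $\pa Q$. This map is the identity near $\pa Q$, so it is Lipschitz on $E_Q\cup\pa Q$. Extend it to a Lipschitz map $Q\to Q$, and by the identity outside $Q$. Since $\pi_Q$ fixes $F$, we have $f(E_Q)\subset\pi_Q(P)\subset\bar B(F,\dl)\cup\pi_Q(Z)$. This is (\ref{goal}).
\end{proof}

\begin{cor}\label{equiv} A cohomologically minimal set is Almgren minimal. The converse holds if $d\ne2$.
\end{cor}

\begin{proof} Let $E$ be rectifiable and let $\varphi$ be a deformation in $Q$. Then $F=\varphi(E_Q)$ is rectifiable. It is a cohomological competitor, because $\varphi^*u$ extends $u|_{\dot E_Q}$ for each class $u$ on $F$. This proves the first statement. If $E$ is Almgren minimal and $d\ne2$, then (\ref{real}) gives $\HH^d(E_Q)\le\HH^d(F)+\e$ for all $\e>0$.
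\end{proof}

\section{Minimality for twisted cones}

\subsection{A common description of the two cones}

Fix $q\in\{2,3\}$ and $a\ge1$, with $a$ even if $q=2$. Put $k=a+2$, write $\R^k=\C\times\R^a$, and set
$$K=\{(u,x)\in\C\times\R^a:\ u^q\in[0,\infty)\},\qquad h(u,x)=(e^{2\pi i/q}u,(-1)^{q-1}x).$$
The set $K$ consists of $q$ half hyperplanes that meet at equal angles along $\{0\}\times\R^a$. The isometry $h$ has order $q$ and determinant $1$, and permutes them cyclically.

We shall move $K$ by a family of linear maps $I_t:\R^k\to\R^N$, $t\in\R^p$, which is periodic up to $h$ with respect to a lattice $\Lambda$.

For $q=2$, take $p=1$, $\Lambda=\pi\Z$, and $I_tv=(v\cos t,v\sin t)\in\R^{2k}$.

For $q=3$, take $p=6$, and identify $\R^6$ isometrically with $\mathfrak t$, normed by $|t|^2=\frac13\sum t_{lj}^2$. Set
$$\Lambda=\{t\in\mathfrak t:\ t_{lj}-t_{l,j+1}\in2\pi\Z\mbox{ for all }l,j\},\qquad I_t(u,x)=(u\,\xi(t),\ x\otimes\zeta(t)).$$

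In both cases we allow $\R^N$ to be any Euclidean space containing the given target. A star denotes the real adjoint, and $\pa_1,\dots,\pa_p$ are derivatives in orthonormal coordinates $t_1,\dots,t_p$.

\begin{lem}\label{family} $1^\circ$ $I^*I=id$, $\ I^*\pa_jI=0$, $\ (\pa_iI)^*\pa_jI=\dl_{ij}\,id$, and $\sum_j\pa_j^2I=-pI$.

$2^\circ$ For each $\lambda\in\Lambda$ there is $m\in\Z_q$ such that $I_{t+\lambda}=I_th^m$ for all $t$. Every $m$ occurs.

$3^\circ$ The operator norm $\|I_s^*I_t\|$ is a continuous $\Lambda$-periodic function of $t-s$. This function does not depend on $a$, and is less than $1$ off $\Lambda$. The operator norms of the derivatives of $I$ are bounded independently of $a$.
\end{lem}

\begin{proof} For $q=2$ this is immediate. Let $q=3$.

$1^\circ$ The $27$ linear forms $t_{1j}+t_{2j'}+t_{3j''}$ have mean $0$, and the mean of their squares is $|t|^2$. For a row with sum zero, $\sum_j(t_{lj}-t_{l,j+1})^2=3\sum_jt_{lj}^2$. So the mean of the squares of the $9$ forms $t_{lj}-t_{l,j+1}$ is also $|t|^2$. Hence $|\xi|=|\zeta|=1$ and
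$$\bar\xi\cdot\pa_j\xi=0,\qquad {\rm Re}\,(\bar\zeta\cdot\pa_j\zeta)=0,\qquad\overline{\pa_i\xi}\cdot\pa_j\xi=\overline{\pa_i\zeta}\cdot\pa_j\zeta=\dl_{ij}.$$
Since $u$ is complex and $x$ is real, these are the first three identities. Within each of the two families the forms have the same norm, by symmetry. Taking traces shows that the square of this norm is $6$. This gives the last identity.

$2^\circ$ For $\lambda\in\Lambda$, the number $\omega_l=e^{i\lambda_{lj}}$ does not depend on $j$, and $\omega_l^3=1$. Translation by $\lambda$ fixes $\zeta$ and multiplies $\xi$ by $\omega_1\omega_2\omega_3$. The matrix with first row $\frac{2\pi}3(1,1,-2)$ and other rows zero gives $m=1$.

$3^\circ$ We have $\|I_s^*I_t\|=\max\{|\overline{\xi(s)}\cdot\xi(t)|,\ |{\rm Re}\,(\overline{\zeta(s)}\cdot\zeta(t))|\}$. The first number is $1$ only if all coordinates of $\xi(t-s)$ are equal, which means $t-s\in\Lambda$. The second is $1$ only if $\zeta(t)=\pm\zeta(s)$. The plus sign means $t-s\in\Lambda$. The minus sign is impossible, because the product of the three coordinates in a row of $\zeta$ is always $1/27$. The bound on the derivatives is clear from the formula for $I_t$.
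\end{proof}

Set $\cT=\R^p/\Lambda$, $D=k-1+p$, and
$$C=\bigcup_tI_t(K)\ \subset\ \hat C=\bigcup_tI_t(\R^k).$$
By $2^\circ$, $C$ is an isometric copy of $C_q^a$.

By $1^\circ$, the map $(t,v)\mapsto I_tv$ induces the metric $|dv|^2+|v|^2|dt|^2$. By $3^\circ$, $I_t(\R^k)\cap I_s(\R^k)=\{0\}$ unless $t-s\in\Lambda$. Therefore $\hat C\bs\{0\}$ is an embedded $(D+1)$-manifold, which fibers over $\cT$ with fiber $\R^k\bs\{0\}$. It is oriented, since $\det h=1$. Moreover $I_tv\in C$ if and only if $v\in K$. With $\kappa=(k-1)/D$ we get
\be\label{vol}
\HH^D(C\cap\bar\B)=|\cT|\int_{K\cap\bar\B}|v|^p\,d\HH^{k-1}(v)=|\cT|\,\kappa\,\HH^{k-1}(K\cap\bar\B).
\ee

We call $\bigcup_tI_t(\{0\}\times\R^a)$ the \emph{spine} of $C$, and its complement in $C$ the \emph{sheet}. The sheet is connected, because $h$ permutes the half hyperplanes transitively. It is a hypersurface of $\hat C\bs\{0\}$. The $h$-invariant normal field $(u,x)\mapsto(iu,0)$ co-orients it, and hence orients it. Near a nonzero point of the spine, the sheet has $q$ branches, and they all induce the same orientation on the spine. Thus $C$, which is semialgebraic and so can be triangulated, is a locally finite cycle with coefficients in $\Z_q$.

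\subsection{A neighborhood whose width does not depend on $a$}

For $0<\e\le1$, let $\cW$ be the open cone of those $X\in\R^N$ for which $|X-I_tI_t^*X|<\e|I_t^*X|$ for some $t$. The function $f_X(t)=\frac12|I_t^*X|^2$ is well defined on $\cT$. For $X\in\cW$ and a maximum point $t$ of $f_X$, we write
\be\label{coord}
v=I_t^*X,\qquad\nu=X-I_tv,\qquad r=|v|,\qquad\sigma=\frac{|\nu|^2}{\e^2r^2}\in[0,1).
\ee

\begin{lem}\label{tube} There is $\e\in(0,1]$, independent of $a$ and $N$, with the following properties. For $X\in\cW$ the maximum point $t(X)\in\cT$ is unique. It depends smoothly on $X$, and
\be\label{jac}
|dt_1\wedge\dots\wedge dt_p|\le r^{-p}(1+\sigma/2)^{1/2}.
\ee
\end{lem}

\begin{proof} By Lemma \ref{family} $3^\circ$, all constants below are independent of $a$ and $N$. Let $t$ be a maximum point, and put $\tau=|\nu|/r<\e$ and $b_j=(\pa_jI)^*X$. By Lemma \ref{family} $1^\circ$, $b_j=(\pa_jI)^*\nu=O(\tau r)$ and $I^*\pa_i\pa_jI=-\dl_{ij}\,id$. Hence $\pa_jf_X=\la v,b_j\ra$, and
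\be\label{hess}
H_{ij}:=-\pa_i\pa_jf_X=r^2\dl_{ij}-\la(\pa_i\pa_jI)v,\nu\ra-\la b_i,b_j\ra .
\ee
For small $\e$ we get $H\ge\frac12r^2\,id$. The third derivatives of $f_X$ are $O(r^2)$ everywhere. So $f_X$ is strictly concave on a ball of fixed radius $\dl_0$ about $t$.

There is a fixed $\eta>0$ such that $\|I_s^*I_t\|\le1-\eta$ whenever $d(s-t,\Lambda)\ge\dl_0$. For such $s$, and $\e<\eta$, we have $|I_s^*X|\le(1-\eta+\tau)r<r$. Thus the maximum is unique and nondegenerate. By the implicit function theorem, $t(X)$ is smooth.

Differentiating the equations $\pa_jf_X(t(X))=0$ with respect to $X$ gives
$$\sum_iH_{ij}\nabla t_i=(\pa_jI)v+Ib_j .$$
The vectors on the right have Gram matrix $r^2\dl_{ij}+\la b_i,b_j\ra$, whose determinant is $r^{2p}(1+O(\tau^2))$. The middle term of (\ref{hess}) is $O(\tau r^2)$, and its trace is $p\la Iv,\nu\ra=0$. So $\det H=r^{2p}(1+O(\tau^2))$ as well. It follows that
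$$|dt_1\wedge\dots\wedge dt_p|^2\le r^{-2p}(1+c\tau^2)=r^{-2p}(1+c\e^2\sigma)$$
for a fixed $c$. Finally we decrease $\e$ so that $2c\e^2\le1$.
\end{proof}

We fix this $\e$, and assume from now on that $a$ is so large that
\be\label{large}D\e\ge4.\ee
Following Lawlor \cite{La}, define $\Psi:\R^N\to\hat C$ by
$$\Psi(X)=(1-\sigma)^{1/D}I_tv\ \mbox{ for }X\in\cW,\qquad\Psi(X)=0\ \mbox{ otherwise}.$$
This map is continuous, $|\Psi(X)|\le|X|$, and $\Psi=id$ on $\hat C$.

Let $\Theta$ be the radial homeomorphism of $\R^k$ with $|\Theta(v)|^{k-1}=\kappa|v|^D$. For a \emph{fixed} $t\in\R^p$, the formulas (\ref{coord}) make sense on the open set $\{X:|\nu|<\e r\}$. On this set we define the smooth map
$$w_t(X)=\Theta\big((1-\sigma)^{1/D}v\big)\in\R^k.$$

\begin{lem}\label{fiber} The Jacobian of $w_t$ on any $(k-1)$-plane is at most $r^p(1-\sigma/2)^{1/2}$.
\end{lem}

\begin{proof} We have $w_t=\rho\,v/r$, where $\rho^{k-1}=\kappa(r^D-\e^{-2}r^{D-2}|\nu|^2)$. Since $\rho$ depends only on $r$ and $|\nu|$, the singular values of $Dw_t$ are $\rho/r$, with multiplicity $k-1$, and $|\nabla\rho|$. So the Jacobian is at most the larger of the two numbers
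$$(\rho/r)^{k-1}=\kappa r^p(1-\sigma)$$
and
$$(\rho/r)^{k-2}|\nabla\rho|=\frac{|\nabla(\rho^{k-1})|}{(k-1)r^{k-2}}=r^p\Big[\Big(1-\frac{D-2}D\sigma\Big)^2+\frac{4\sigma}{D^2\e^2}\Big]^{1/2}.$$
The first satisfies the bound because $\kappa<1$. By (\ref{large}) we have $D\ge4$, and the bracket is at most $(1-\sigma/2)^2+\sigma/4\le1-\sigma/2$.
\end{proof}

\subsection{Separation and minimality}

Call a closed set $Z\subset\R^k$ an \emph{$R$-separator} if it coincides with $K$ outside $\bar B(0,R)$, and separates any two points outside that ball which lie in different components of $\R^k\bs K$. Every $R$-separator satisfies
\be\label{sep}\HH^{k-1}(Z\cap\bar B(0,R))\ge R^{k-1}\HH^{k-1}(K\cap\bar\B).\ee
For $q=2$ this follows by orthogonal projection onto $K$. For $q=3$ it is the paired calibration inequality for $\Y\times\R^a$ \cite{LM}, obtained from the three constant fields given by the vertices of an equilateral triangle of side $1$ in $\C$.

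\begin{lem}\label{slice} Let $\varphi$ be a deformation in $\bar\B\subset\R^N$. For every $t$, the set
$$Z_t=\{v\in\R^k:\ I_tv\in\Psi(\varphi(C))\}$$
is a $1$-separator.
\end{lem}

\begin{proof} The map $\Psi\circ\varphi$ sends $C\cap\bar\B$ onto a compact subset of $\bar\B$, and fixes $C\bs\B$ pointwise. So $Z_t$ is closed and coincides with $K$ outside $\bar\B$.

Suppose that the separation property fails. Since $k\ge3$, general position gives a smooth properly embedded line $\gamma\subset\R^k\bs Z_t$ that avoids $\{0\}\times\R^a$ and is transverse to $K$, and whose two ends are radial half lines in different components of $\R^k\bs K$. Label these components cyclically by $\Z_q$. Each crossing of $K$ changes the label by the sign of the crossing. So the signed number of crossings is nonzero modulo $q$.

The curve $\gamma'=I_t(\gamma)$ is closed in $\hat C$ and lies in the oriented manifold $\hat C\bs\{0\}$. By excision it has a Thom class $c\in H^D(\hat C,\hat C\bs\gamma';\Z_q)$. Put $X=C\cap\bar B(0,2)$ and $L=C\cap\pa B(0,2)$, and let $[X]\in H_D(X,L;\Z_q)$ be the class defined by the oriented sheet. The maps
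$$g_s=\Psi\circ\big((1-s)\,id+s\varphi\big):(X,L)\to(\hat C,\hat C\bs\gamma'),\qquad0\le s\le1,$$
form a homotopy of pairs. The map $g_0$ is the inclusion. So $\la g_0^*c,[X]\ra$ is, up to sign, the signed number of crossings, and is not zero. But $g_1(X)$ misses $\gamma'$, so $g_1^*c=0$. This is a contradiction.
\end{proof}

\begin{pro}\label{min} Assume (\ref{large}). For every deformation $\varphi$ in $\bar\B\subset\R^N$,
\be\label{loc}\HH^D\big(\varphi(C\cap\bar\B)\cap\cW\big)\ge\HH^D(C\cap\bar\B).\ee
In particular, $C$ is an Almgren minimal cone.
\end{pro}

\begin{proof} The set $S=\varphi(C\cap\bar\B)\cap\cW$ is $D$-rectifiable. Let $t$ run over a fundamental domain of $\Lambda$, and set $S_t=\{X\in S:t(X)=t\}$. For almost every $t$ this set is $(k-1)$-rectifiable.

By the definitions, $\Theta(Z_t\cap\bar\B)\subset w_t(S_t)\cup\{0\}$. By Lemma \ref{slice}, $\Theta(Z_t)$ is an $R$-separator with $R^{k-1}=\kappa$. Hence (\ref{sep}), the area formula and Lemma \ref{fiber} give, for almost every $t$,
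$$\kappa\,\HH^{k-1}(K\cap\bar\B)\le\HH^{k-1}(w_t(S_t))\le\int_{S_t}r^p(1-\sigma/2)^{1/2}\,d\HH^{k-1}.$$
We integrate in $t$ and apply the coarea formula \cite[3.2.22]{Fe}. The coarea factor of $X\mapsto t(X)$ along $S$ is at most $|dt_1\wedge\dots\wedge dt_p|$. So (\ref{vol}) and (\ref{jac}) yield
$$\HH^D(C\cap\bar\B)\le\int_S(1-\sigma/2)^{1/2}(1+\sigma/2)^{1/2}\,d\HH^D\le\HH^D(S).$$
This is (\ref{loc}). Minimality follows by scaling.
\end{proof}

\section{Non-minimality of the product}

\begin{lem}\label{torsion} Let $C$, $q$, $D$ be as in Section 3, and put $X=C\cap\bar\B$, $L=C\cap\pa\B$. Then
$$H^D(X,L;\Z)\cong H^D(X,L\cup\{0\};\Z)\cong\Z_q.$$
\end{lem}

\begin{proof} Triangulate $X$ so that $L$, the origin and the part of the spine in $X$ are subcomplexes. Orient the $D$-simplices like the sheet. Both groups have one generator for each $D$-simplex, and one relation for each $(D-1)$-simplex not contained in $L$.

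If such a $(D-1)$-simplex is not in the spine, it is a face of two $D$-simplices, which induce opposite orientations on it. Its relation identifies the two generators. The sheet is a connected manifold, so these relations identify all the generators. A $(D-1)$-simplex in the spine is a face of $q$ simplices, which induce the same orientation on it. Its relation says that $q$ times the generator is zero.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{A}.} Choose $a_0$ so that (\ref{large}) holds for both values of $q$. Part $1^\circ$ follows from Proposition \ref{min} and Remark \ref{amb}.

$2^\circ$ Let $E=C_2^a\times C_3^b$ and $d=a+b+9$. Let $(X_2,L_2)$ and $(X_3,L_3)$ be the pairs of Lemma \ref{torsion} for the two cones. Then $(E_Q,\dot E_Q)=(X_2,L_2)\times(X_3,L_3)$. The cellular cochain complex of a product is the tensor product of the cochain complexes. The top cohomology group is a cokernel, and the tensor product is right exact. So for every $G$,
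\be\label{zero}\ch^d(E_Q,\dot E_Q;G)\cong\Z_2\otimes\Z_3\otimes G=0.\ee
By (\ref{rel}), the set $F=\dot E_Q$ is a cohomological competitor, and its $\HH^d$ measure is zero.

Apply Theorem \ref{realize} with $Q'=(1+\eta)Q$. It gives a deformation in $Q'$ which maps $E_{Q'}$ onto a set of measure at most $((1+\eta)^d-1)\HH^d(E_Q)+\eta$. We take $\eta$ small and rescale $Q'$ to $Q$.

$3^\circ$ Now both cones have the same dimension $D$. Place the targets of the two families $I_t$ in orthogonal subspaces of one space $\R^N$. Since $\e\le1$, a point of either neighborhood $\cW$ has a larger component in the corresponding subspace than in the other one. So the two neighborhoods are disjoint. Adding the two inequalities (\ref{loc}) shows that the union $C$ is Almgren minimal.

Let $E=C\times C$ and $Q=\bar\B\times\bar\B$. Let $F$ be the compact set obtained from $E_Q$ by removing the relatively open subset
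$$\big(X_2\bs(L_2\cup\{0\})\big)\times\big(X_3\bs(L_3\cup\{0\})\big).$$
By excision and Lemma \ref{torsion}, $\ch^{2D}(E_Q,F;G)=0$ as in (\ref{zero}). So every class of degree $2D-1$ on $F$ extends to $E_Q$. Thus $F$ is a cohomological competitor, with smaller measure than $E_Q$. By Corollary \ref{equiv}, $E$ is not Almgren minimal.\hfill$\Box$

\section{Products with a line and with a minimizing boundary}

\subsection{Minimality of the product}

Let $V\subset\R^m$ be open and convex, with $m\ge2$. An \emph{area minimizing boundary} in $V$ is the support $M$ of the perimeter measure of a set $\Omega^+\subset V$ that minimizes perimeter under compactly supported changes. We use the following standard facts \cite{Ma}. One can take $\Omega^+$ open, with $M=V\cap\pa\Omega^+$. The perimeter measure is the restriction of $\HH^{m-1}$ to $M$, and is locally Ahlfors regular. The set $M$ is smooth outside a relatively closed $\HH^{m-1}$-null set. We put $\Omega^-=V\bs\overline{\Omega^+}$.

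If $E$ is $d$-rectifiable, then $E\times M$ is rectifiable, and $\HH^{d+m-1}$ on it is the product measure. Over the smooth part of $M$ this is \cite[3.2.23]{Fe}. By Ahlfors regularity, a compact piece of the singular set is covered by $o(\dl^{1-m})$ balls of radius $\dl$. So its product with $E$ is a null set.

\begin{thm}\label{prod} Let $E$ be cohomologically minimal in $U$, of any dimension $d\ge1$. Let $M$ be an area minimizing boundary in $V$. Then $E\times M$ is Almgren minimal in $U\times V$.
\end{thm}

It is enough to test with deformations $\Phi$ in a product of bodies $Q\times R\subset U\times V$ which equal the identity near $\pa(Q\times R)$. Fix such a $\Phi$, and put $A=\Phi(E_Q\times M)$.

A \emph{crossing arc} is a simple polygonal arc $\gamma\subset V$ from a point of $\Omega^-\bs R$ to a point of $\Omega^+\bs R$. For such an arc, put $A_\gamma=A\cap(Q\times\gamma)$, and let $F_\gamma\subset Q$ be the projection of $A_\gamma$ to the first factor.

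\begin{lem}\label{cross} For every crossing arc $\gamma$, the set $F_\gamma$ is a cohomological competitor for $E$ in $Q$.
\end{lem}

\begin{proof} The set $F_\gamma$ is compact. It contains $\dot E_Q$, because $\gamma$ meets $M$ and $\Phi=id$ on $\pa Q\times V$. We check (\ref{rel}). Represent a class of $\ch^d(Q,F_\gamma;G)$ by $u\in H^d(Q,N;G)$, where $N$ is a relatively open neighborhood of $F_\gamma$ in $Q$.

Let $V'$ be $V$ without the two endpoints of $\gamma$. Let $c\in H^{m-1}(V',V'\bs\gamma;\Z)$ be the class given by the intersection number with $\gamma$. Then
$$u\times c\in H^{d+m-1}(Q\times V',W;G),\qquad\mbox{where }W=(N\times V')\cup(Q\times(V'\bs\gamma)).$$
The endpoints of $\gamma$ lie outside $R\cup M$. Hence the maps $\Phi_s=(1-s)\,id+s\Phi$ send $Q\times V'$ into itself, and $A\subset Q\times V'$. By the definition of $F_\gamma$, $A$ lies in the relatively open set $W$.

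Choose bodies $R',R''$ with $R\cup\gamma\subset R'\subset(R'')^\circ$ and $R''\subset V$. By compactness, there are a relatively open neighborhood $N_1$ of $E_Q$ in $Q$ and an open neighborhood $O\subset V'$ of $M\cap R''$ such that $\Phi(N_1\times O)\subset W$. Let $N_0\subset N\cap N_1$ be a relatively open neighborhood of $\dot E_Q$ such that $\Phi=id$ on $N_0\times V$. Then
$$\Phi_s:(N_1,N_0)\times(O,O\bs R')\to(Q\times V',W)$$
is a homotopy of pairs, and the image of $\Phi_1$ lies in $W$. Therefore
\be\label{crossprod}u|_{(N_1,N_0)}\times c|_{(O,O\bs R')}=0.\ee

Take a fine grid in $\R^m$. Consider the boundary of the sum of the positively oriented cubes contained in $\Omega^+\cap R''$. Let $T$ be the sum of those faces of this boundary that meet $R'$. If the grid is fine enough, $T$ is a relative cycle of $(O,O\bs R')$. Also $\la c,T\ra=\pm1$, since one endpoint of $\gamma$ is interior to the union of the cubes and the other is exterior to it. The slant product of (\ref{crossprod}) with $T$ gives $u|_{(N_1,N_0)}=0$. This proves (\ref{rel}).
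\end{proof}

\noindent\textbf{Proof of Theorem \ref{prod}.} We use the distance function argument familiar from max-flow min-cut duality. Let $\alpha=\HH^d(E_Q)$, which we may assume positive. Define a Radon measure on $V$ by $\mu(Y)=\HH^{d+m-1}(A\cap(Q\times Y))$. We have to prove
\be\label{want}\alpha\,\HH^{m-1}(M\cap R)\le\mu(R).\ee

Let $V_1$ be a convex open neighborhood of $R$ with compact closure in $V$. For small $\dl$, let $\eta_\dl\ge0$ be an even mollifier supported in $B(0,\dl)$, and put $\rho_\dl=\mu*\eta_\dl$ on $V_1$.

Let $\ell=[y_0,y_0+Le]\subset V_1$ be a segment, with $|e|=1$. Apply the coarea formula on $A$ to the projection onto $e^\perp\subset\R^m$, with the weight $(x,y)\mapsto\int_0^L\eta_\dl(y-y_0-se)\,ds$. It shows that $A\cap(Q\times(\ell+z))$ is $d$-rectifiable for almost every $z$, and that
$$\int\eta_\dl(z)\,\HH^d\big(A\cap(Q\times(\ell+z))\big)\,dz\le\int_\ell\rho_\dl\,d\HH^1.$$

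Set $S^\pm_\dl=\{y\in V_1:\bar B(y,\dl)\subset\Omega^\pm\bs R\}$. Let $\gamma$ be a simple polygonal arc in $V_1$ from $S_\dl^-$ to $S_\dl^+$. Each translate $\gamma+z$ with $|z|\le\dl$ is a crossing arc. By Lemma \ref{cross} and the minimality of $E$, we have $\HH^d(A_{\gamma+z})\ge\HH^d(F_{\gamma+z})\ge\alpha$ for almost every such $z$. Summing over the segments of $\gamma$ gives
\be\label{length}\int_\gamma\rho_\dl\,d\HH^1\ge\alpha.\ee
By removing loops, the same bound holds for all polygonal paths from $S^-_\dl$ to $S^+_\dl$.

For $y\in V_1$, let
$$v_\dl(y)=\min\Big\{1,\ \frac1\alpha\inf_\gamma\int_\gamma\rho_\dl\,d\HH^1\Big\},$$
where $\gamma$ runs over the polygonal paths in $V_1$ from $S^-_\dl$ to $y$. Then $|\nabla v_\dl|\le\rho_\dl/\alpha$. Also $v_\dl=0$ on $S_\dl^-$, and $v_\dl=1$ on $S^+_\dl$ by (\ref{length}).

As $\dl\to0$, a subsequence converges in $L^1(V_1)$ to a $BV$ function $v$ with $\alpha|Dv|(V_1)\le\mu(\bar V_1)$. Almost everywhere on $V_1\bs R$, $v$ is the characteristic function of $\Omega^+$. So the sets $\{v>s\}$, $0<s<1$, are competitors for $\Omega^+$. The coarea formula for $BV$ functions gives
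$$\alpha\,\HH^{m-1}(M\cap V_1)\le\alpha|Dv|(V_1)\le\mu(\bar V_1).$$
Letting $V_1$ decrease to $R$ proves (\ref{want}).\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{B} $1^\circ$.} By Corollary \ref{equiv}, $E$ is cohomologically minimal, so Theorem \ref{prod} applies. For $E\times\R^k$, take $M=\R^k\times\{0\}\subset\R^{k+1}$ and use Remark \ref{amb}.\hfill$\Box$

\subsection{The exceptional dimension}

Together with Corollary \ref{equiv}, the next proposition proves Theorem \ref{C}.

\begin{pro}\label{two} Let $E$ be a two-dimensional Almgren minimal set in $U$. Then $E\times\R$ is Almgren minimal in $U\times\R$ if and only if $E$ is cohomologically minimal.
\end{pro}

\begin{proof} The ``if'' part follows from Theorem \ref{prod} and Remark \ref{amb}. Suppose that $E\times\R$ is Almgren minimal. Its dimension is $3$, so it is cohomologically minimal.

Let $F$ be a rectifiable cohomological competitor for $E$ in $Q$, with finite measure. Let $T$ be the union of the segments from a fixed point of $Q$ to the points of $E_Q\cup F$. It is compact, contractible and $3$-rectifiable, and $\HH^3(T)<\infty$. With $J=[-L,L]$, put
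$$F'=(F\times J)\cup(T\times\pa J).$$
This set contains $(E\times\R)\cap\pa(Q\times J)$. Since $\ch^*(Q,T;G)=0$, excision and suspension give
$$\ch^3(Q\times J,F';G)\cong\ch^3\big((Q,F)\times(J,\pa J);G\big)\cong\ch^2(Q,F;G).$$
Likewise $\ch^3((E_Q,\dot E_Q)\times(J,\pa J);G)\cong\ch^2(E_Q,\dot E_Q;G)$. These isomorphisms commute with restriction. By (\ref{rel}), $F'$ is a cohomological competitor for $E\times\R$ in $Q\times J$. Hence
$$2L\,\HH^2(E_Q)\le2L\,\HH^2(F)+2\HH^3(T).$$
Divide by $2L$ and let $L\to\infty$.
\end{proof}

To obtain a minimal set that is not cohomologically minimal, we use Labourie's form of the direct method (\cite{Lab}, the corollary ``Direct method'' in Section 1.2, with empty sliding boundary).

\smallskip
\emph{Let $X\subset\R^n$ be open. Let $\cal A$ be a class of relatively closed subsets of $X$ with $\inf_{\cal A}\HH^d<\infty$. Suppose that $f(A)\in\cal A$ whenever $A\in\cal A$ and $f:A\to X$ is Lipschitz and equals the identity outside a compact subset of $A$. Then every minimizing sequence has a subsequence $(A_j)$ such that $\HH^d\llcorner A_j$ converges weakly in $X$ to $\HH^d\llcorner E$. Here $E$ is the support of the limit measure, and $E$ is Almgren minimal in every open ball contained in $X$.}
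\smallskip

(The minimality inequality in \cite{Lab} is written on the set of moved points. It is equivalent to ours by \cite[Proposition 4.10]{DJT}.)

\medskip
\noindent\textbf{Proof of Theorem \ref{B} $2^\circ$.} \emph{Step 1: the boundary curve.} For small $\e>0$, let $\Sigma\subset\bar\B\subset\R^3$ be the union of the disc $\bar\B\cap\{x_3=0\}$ and the two bands
$$\{x\in\pa\B:\ x_3\ge0,\ |x_2|\le\e\},\qquad\{x\in\pa\B:\ x_3\le0,\ |x_1|\le\e\}.$$
It is a torus with one hole, of area $\pi+4\pi\e$. Its boundary $\Gamma\subset\pa\B$ is a Jordan curve made of eight circular arcs that meet at right angles. The group $\pi_1(\Sigma)$ is free on two loops $g_+,g_-$, which pass once through the upper and the lower band respectively. With suitable orientations, $\Gamma$ represents their commutator. In particular,
\be\label{null}\ch^1(\Sigma;G)\to\ch^1(\Gamma;G)\mbox{ is zero for every }G.\ee

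Let $X=\R^3\bs\Gamma$. Consider the Lipschitz maps from the closed unit disc to $\R^3$ that extend a fixed Lipschitz parametrization of $\Gamma$. Let $\cal A$ be the class of their images, with $\Gamma$ removed. It satisfies the hypotheses of the direct method. By projection, there is a minimizing sequence $(A_j)$ in the convex hull of $\Gamma$. This hull meets $\pa\B$ only in $\Gamma$. So the limit $E$ lies in $\B$, has finite measure and is Almgren minimal in $\B$, and $E\cup\Gamma$ is compact.

\emph{Step 2: $\HH^2(E)>\HH^2(\Sigma)$.} Let $p_i$ be the orthogonal projection onto the plane $\{x_i=0\}$. Consider the compact sets
$$\Delta_3=\{x:\ x_3=0,\ |x_1|\ge2\e,\ |x_2|\ge2\e,\ |x|^2\le1-\e\},$$
$$\Delta_i=\{x:\ x_i=0,\ (-1)^ix_3\ge\e,\ |x|^2\le1-\e\},\quad i=1,2.$$
The compact set $Z=\bar\B\cap\bigcup_ip_i^{-1}(\Delta_i)$ is contained in $X$.

A line $p_3^{-1}(y)$ with $y\in\Delta_3$ meets $\Sigma$ once, transversally, and so it links $\Gamma$. Hence $p_3(A_j\cap Z)\supset\Delta_3$.

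Next take $y_1\in\Delta_1$ and $y_2\in\Delta_2$. The lines $p_1^{-1}(y_1)$ and $p_2^{-1}(y_2)$ miss $\Sigma$, lie on opposite sides of $\{x_3=0\}$, and link $g_-$ and $g_+$ once, respectively. By van Kampen's theorem, the fundamental group of the complement of the two lines is free on $g_-$ and $g_+$. So $\Gamma$ is not contractible there, and $A_j$ meets one of the two lines. As $y_1$ and $y_2$ are arbitrary, $p_i(A_j\cap Z)\supset\Delta_i$ for $i=1$ or for $i=2$.

Let $(n_1,n_2,n_3)$ be the unit normal of the rectifiable set $A_j$. Then $\HH^2(p_i(A_j\cap Z))\le\int_{A_j\cap Z}|n_i|\,d\HH^2$. Since $\Delta_1$ and $\Delta_2$ have the same area, Minkowski's inequality gives
$$\HH^2(A_j\cap Z)\ge\big(\HH^2(\Delta_3)^2+\HH^2(\Delta_1)^2\big)^{1/2}.$$
Because $Z$ is compact, $\HH^2(E)$ satisfies the same bound. As $\e\to0$, the bound tends to $\sqrt5\,\pi/2$, while $\HH^2(\Sigma)\to\pi$. We fix $\e$ so that $\HH^2(E)>\HH^2(\Sigma)$.

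\emph{Step 3: a better cohomological competitor.} Let $\rho=d(\cdot,\Gamma)$ and $L_\dl=E\cap\{\rho=\dl\}$. By the coarea formula, there is a sequence $\dl\to0$ along which $L_\dl$ is $1$-rectifiable and $\dl\,\HH^1(L_\dl)\to0$. Let $r$ be a Lipschitz retraction of a neighborhood of $\Gamma$ onto $\Gamma$. The union $J_\dl$ of the segments $[x,r(x)]$, $x\in L_\dl$, is compact and $2$-rectifiable. Its area is at most a constant times $\dl\,\HH^1(L_\dl)$.

Choose a closed ball $Q\subset\B$ whose interior contains the compact set $E\cap\{\rho\ge\dl\}$. Put
$$F=\big(E_Q\cap\{\rho\le\dl\}\big)\cup\pi_Q(J_\dl\cup\Sigma).$$
Then $\dot E_Q\subset F\subset Q$. The inclusion $L_\dl\to F$ is homotopic to $\pi_Q\circ r$, which factors through the inclusion $\Gamma\to\Sigma$. By (\ref{null}), every $u\in\ch^1(F;G)$ vanishes on $L_\dl$. By Mayer--Vietoris, there is a class on $E_Q$ that equals $u$ on $E_Q\cap\{\rho\le\dl\}$ and $0$ on $E\cap\{\rho\ge\dl\}$. So $F$ is a cohomological competitor.

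As $\dl\to0$ we have $\HH^2(F)\le\HH^2(\Sigma)+o(1)$ and $\HH^2(E_Q)\to\HH^2(E)$. By Step 2, $E$ is not cohomologically minimal. By Proposition \ref{two}, $E\times\R$ is not Almgren minimal.\hfill$\Box$

\section{New singularities, and the remaining cases}

\begin{cor} Let $C$ be an Almgren minimal cone of dimension different from $2$. Let $M_1,\dots,M_l$ be singular cones that are area minimizing boundaries, for instance Simons cones. Then $C\times M_1\times\dots\times M_l\times\R^k$ is an Almgren minimal cone for every $k\ge0$.
\end{cor}

\begin{proof} Apply Theorem \ref{B} $1^\circ$ repeatedly. Each $M_i$ has dimension at least $7$, so dimension $2$ never occurs.
\end{proof}

For example, $C$ can be one of the minimal cones of Theorem \ref{A}, or the cone $\T\times\T$ of \cite{HLZ}.

\begin{cor} For all $n\ge2$ and $k\ge1$, the product with $\R^k$ of an Almgren minimal set of dimension $n-1$ in $\R^n$ is Almgren minimal.
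\end{cor}

\begin{proof} For $n\ne3$ this is Theorem \ref{B} $1^\circ$. For $n=3$, Caselli and Lihn \cite{CL} prove that such a set is, up to a null set, empty, a plane, a $\Y$ or a $\T$. These cones have constant paired calibrations \cite{LM}, which also calibrate their products with $\R^k$.
\end{proof}

\begin{rem} The following cases are not decided here.

$1^\circ$ The set in Theorem \ref{B} $2^\circ$ is minimal in a ball. We do not know whether a two-dimensional cone, or a two-dimensional set that is minimal in all of $\R^n$ with $n\ge4$, can behave in the same way. By Proposition \ref{two}, it would have to fail to be cohomologically minimal.

$2^\circ$ The cones in Theorem \ref{A} have large dimension and codimension, and we have not computed $a_0$. The torsion argument says nothing about the product of two sets of codimension one.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Al} F. J. Almgren, Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints, Mem. Amer. Math. Soc. 4 (1976), no. 165.

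\bibitem{CL} M. Caselli and Z. Lihn, Tetrahedral points and classification of Almgren-minimizing sets in $\R^3$, arXiv:2610.24362.

\bibitem{DJT} G. David, H\"older regularity of two-dimensional almost-minimal sets in $\R^n$, Ann. Fac. Sci. Toulouse Math. 18 (2009), 65--246.

\bibitem{DS} G. David and S. Semmes, Uniform rectifiability and quasiminimizing sets of arbitrary codimension, Mem. Amer. Math. Soc. 144 (2000), no. 687.

\bibitem{DK} A. De Rosa and S. Kolasi\'nski, Equivalence of the ellipticity conditions for geometric variational problems, Comm. Pure Appl. Math. 73 (2020).

\bibitem{Fe} H. Federer, Geometric Measure Theory, Springer, 1969.

\bibitem{HP} J. Harrison and H. Pugh, General methods of elliptic minimization, arXiv:1603.04492.

\bibitem{HLZ} S. Huang, X. Liang and Z. Zhang, Almgren minimality of products of simplex-skeleton cones, arXiv:2610.27845.

\bibitem{Hu} P. J. Huber, Homotopical cohomology and \v Cech cohomology, Math. Ann. 144 (1961), 73--76.

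\bibitem{HW} W. Hurewicz and H. Wallman, Dimension Theory, Princeton University Press, 1941.

\bibitem{KL} M. Kerckhove and G. Lawlor, A family of stratified area-minimizing cones, Duke Math. J. 96 (1999), 401--424.

\bibitem{Lab} C. Labourie, Weak limits of quasiminimizing sequences, J. Geom. Anal. 31 (2021); arXiv:2002.08876.

\bibitem{La} G. Lawlor, A sufficient criterion for a cone to be area-minimizing, Mem. Amer. Math. Soc. 91 (1991), no. 446.

\bibitem{LM} G. Lawlor and F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, Pacific J. Math. 166 (1994), 55--83.

\bibitem{L1} X. Liang, Topological minimal sets and their applications, arXiv:1103.3871.

\bibitem{L2} X. Liang, Almgren and topological minimality for the set $Y\times Y$, J. Funct. Anal. 266 (2014); arXiv:1203.0564.

\bibitem{L3} X. Liang, On the Almgren minimality of the product of a paired calibrated set and a calibrated manifold of codimension 1, Calc. Var. Partial Differential Equations (2024).

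\bibitem{L4} X. Liang, On the Almgren minimality of the product of a paired calibrated set with a calibrated set of codimension 1 with singularities, and new Almgren minimal cones, arXiv:2404.13587.

\bibitem{Ma} F. Maggi, Sets of Finite Perimeter and Geometric Variational Problems, Cambridge University Press, 2012.

\bibitem{Re} E. R. Reifenberg, Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type, with an appendix by J. F. Adams, Acta Math. 104 (1960), 1--92.

\bibitem{Sp} E. H. Spanier, Algebraic Topology, McGraw-Hill, 1966.

\bibitem{Ta} J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, Ann. of Math. 103 (1976), 489--539.

\bibitem{Wh} B. White, Existence of least-area mappings of $N$-dimensional domains, Ann. of Math. 118 (1983), 179--185.

\bibitem{Zh} Y. Zhang, Some configuration results for area-minimizing cones, arXiv:2510.17240.

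\end{thebibliography}
\end{document}
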